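\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\dif}{\mathrm d}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\PD}{\mathrm{PD}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rc}{\mathring{R}}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\numberwithin{equation}{section}

\title{Pinched Einstein metrics of negative curvature\\ with non-zero Pontryagin class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, in every dimension $n\ge4$, closed Einstein manifolds of negative sectional curvature with holonomy $\mathrm{SO}(n)$ whose first rational Pontryagin class is non-zero. The metrics are strictly $\frac1{n-1}$-pinched. In particular, there are closed strictly $1/4$-pinched Einstein four-manifolds of non-zero signature. The manifolds are double covers of arithmetic hyperbolic manifolds, branched along nearly totally geodesic submanifolds with twisted normal bundle.
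\end{abstract}

\section*{Introduction}
Few closed Einstein manifolds of negative sectional curvature are known, see \cite{L} for a recent survey in dimension four. Apart from locally symmetric spaces, there are the K\"ahler--Einstein examples of Guenancia and Hamenst\"adt \cite{GH} and the metrics on Gromov--Thurston manifolds \cite{GT} found by Fine and Premoselli \cite{FP} in dimension four and by Hamenst\"adt and J\"ackel \cite{HJ} in all dimensions, see also \cite{H}. Gromov--Thurston manifolds are covers of hyperbolic manifolds branched along totally geodesic submanifolds. These submanifolds have flat normal bundle, so the rational Pontryagin classes of the covers vanish. All the known examples with a non-zero rational Pontryagin class therefore have special holonomy, and none of them is odd-dimensional or strictly $\frac14$-pinched. Without the Einstein condition, such manifolds were constructed by Ontaneda \cite{O}, with curvature arbitrarily close to $-1$. The resulting geography problem in dimension four is studied in \cite{BKM}. To our knowledge it has remained open whether negatively curved Einstein manifolds of generic holonomy can have non-zero rational Pontryagin classes.

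Cort\'es and Saha \cite{CS} consider Einstein deformations of real hyperbolic $4$-space, namely the one-loop deformed universal hypermultiplet and Pedersen's metrics \cite{P}, in which one direction is twisted by a non-closed one-form. They diagonalise the curvature operator and read off from its spectrum that the twisting makes the Weyl tensor chiral while the curvature can stay negatively pinched. We obtain a similar effect on closed manifolds, starting from metrics of the form
\begin{equation}\label{eq:ansatz}
\frac{\dif u^2}{f(u)}+f(u)\,\vartheta^2+u^2g_\Sigma ,
\end{equation}
where $\vartheta$ is a connection form on a circle bundle over an almost hyperbolic manifold $(\Sigma^{n-2},g_\Sigma)$. For hyperbolic $\Sigma$ and $\dif\vartheta=0$ this is the model used in \cite{FP,HJ}. Here $\dif \vartheta$ is pointwise small but has non-zero cohomology class. The explicit spectrum of the curvature operator gives the pinching, and it also gives both of the linear estimates needed to solve the Einstein equation.

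We prove that for every $n\ge4$ there are closed, strictly $\frac1{n-1}$-pinched, negatively curved Einstein $n$-manifolds with holonomy $\mathrm{SO}(n)$ and $p_1\ne0$ in rational cohomology, see Theorem \ref{main}. In dimension four they have non-zero signature and pinching better than $0.38$, see Corollary \ref{four}. Our pinching constants do not approach $1$, and we do not know whether Ontaneda's theorem holds in full for Einstein metrics.

The main new ingredient is the branch locus. In Section \ref{secSigma} we construct, from two linked curves in $\bR^3$, closed submanifolds of codimension two in arithmetic hyperbolic manifolds that have arbitrarily small second fundamental form and non-zero normal Euler class. Piecewise geodesic surfaces with twisted normal bundle go back to Gromov, Lawson and Thurston \cite{GLT} and were placed in closed hyperbolic $4$-manifolds in \cite{MRS}, but with a definite amount of bending. Our building blocks resemble those of Charney and Davis \cite{CD}. Sections \ref{secCurv} and \ref{secPinch} treat the untwisted model. In Section \ref{secOpen} we solve the Einstein equation on the normal bundle of the branch locus by a barrier argument of the kind used by Graham and Lee \cite{GL}. In Section \ref{secClosed} we close up by the $L^2$ method of \cite{FP}, using subgroup separability as in \cite{HJ}. The branch locus is not null-homologous, so the branched cover is obtained only after passing to a finite cover, a device which also appears in \cite{ST}.

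\section{Nearly geodesic submanifolds with twisted normal bundle}\label{secSigma}
Throughout, $n\ge4$ and $m:=n-1$. Let $\bR^{n,1}$ carry the form $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$, and let $\bH\subset\bR^{n,1}$ be the hyperboloid model of hyperbolic space. The isometries in $\mathrm{SO}_0(\bR^{n,1})$ with entries in $\bZ[\sqrt2]$ form a cocompact lattice. By \cite{BHW,HW2} it has a torsion-free subgroup $\Gamma$ of finite index which is the fundamental group of a compact special cube complex. Consequently $\Gamma$ and its subgroups of finite index have the following properties.
\begin{itemize}
\item[(P1)] Every convex cocompact subgroup is an intersection of subgroups of finite index, and is a retract of some subgroup of finite index \cite{HW1}.
\item[(P2)] Every class in $H^2(\,\cdot\,;\bZ/2)$ restricts to zero on some subgroup of finite index. This holds because these groups are good in the sense of Serre, see \cite{MZ}.
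\end{itemize}
We use (P1) mostly in the following form. Let a convex cocompact subgroup $\Lambda$ act cocompactly on a closed set $Y\subset\bH$, and let $\rho>0$. Then there is a subgroup $\Gamma'\supset\Lambda$ of finite index such that
\begin{equation}\label{eq:sep}
d(\gamma Y,Y)>\rho\quad\text{for all }\gamma\in\Gamma'\setminus\Lambda ,
\end{equation}
since the elements to be excluded form finitely many double cosets of $\Lambda$.

Write $\bR^{n,1}=U\oplus\bR^4$, where $\bR^4$ is spanned by the last four basis vectors. For a subspace $V\supset U$ defined over $\bQ$, put $\bH_V:=\bH\cap V$ and let $\Gamma_V\subset\Gamma$ be the subgroup acting trivially on $V^\perp$. It is an arithmetic group of an anisotropic form, so it acts cocompactly on $\bH_V$. In particular $Z:=\bH_U/\Gamma_U$ is a closed oriented manifold of dimension $n-4$. By (P1) we may shrink $\Gamma$, keeping $\Gamma_U$, so that $\Gamma$ retracts onto $\Gamma_U$. Put $M_0:=\bH/\Gamma$. Then
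\begin{equation}\label{eq:Z}
\text{$Z$, and any lift of $Z$ to a cover of $M_0$, is non-zero in rational homology.}
\end{equation}

Fix disjoint smooth closed curves $\alpha,\beta:\bR/\bZ\to\bR^3$ with linking number one. Let $l$ be a large integer and $\eps:=1/l$. For $i,j\in\bZ/l$ choose $\alpha_i,\beta_j\in\bQ^3$ within distance $\eps$ of $\alpha(i/l)$ and $\beta(j/l)$, and put
\[
a_i:=(1,\alpha_i),\quad b_j:=(1,\beta_j)\in\bR^4,\qquad V_{ij}:=U+\bR a_i+\bR b_j .
\]
The angle between the lines $\bR a_i$ and $\bR b_j$ is at least some $\theta_0>0$ independent of $l$. The next lemma is a combination theorem of a familiar type, compare \cite{BC}.

\begin{Lem}\label{pieces}
For every sufficiently large $\rho$ there are subgroups of finite index $\Lambda_i^A\subset\Gamma_{U+\bR a_i}$, $\Lambda_j^B\subset\Gamma_{U+\bR b_j}$ and $\Lambda_{ij}\subset\Gamma_{V_{ij}}$, with $\Gamma_U\subset\Lambda^A_i\subset\Lambda_{ij}$ and $\Gamma_U\subset\Lambda^B_j\subset\Lambda_{ij}$, such that the closed manifolds
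\[
A_i:=\bH_{U+\bR a_i}/\Lambda_i^A,\qquad B_j:=\bH_{U+\bR b_j}/\Lambda_j^B,\qquad F_{ij}:=\bH_{V_{ij}}/\Lambda_{ij}
\]
have the following properties.
\begin{itemize}
\item[(a)] $Z$ embeds in $A_i$ and in $B_j$, and its distinct lifts are more than $\rho$ apart.
\item[(b)] $A_i$ and $B_j$ embed in $F_{ij}$ and meet exactly in $Z$. Two distinct lifts of these hypersurfaces to $\bH_{V_{ij}}$ either form a translate of the pair $(\bH_{U+\bR a_i},\bH_{U+\bR b_j})$ or are at least $\rho/2$ apart.
\end{itemize}
\end{Lem}
\begin{proof}
Apply \eqref{eq:sep} to $\Gamma_U$ and $\bH_U$, and intersect the resulting subgroup with $\Gamma_{U+\bR a_i}$ and $\Gamma_{U+\bR b_j}$. This gives $\Lambda^A_i$ and $\Lambda^B_j$ satisfying (a).

Fix $i,j$ and consider the Bass--Serre tree of $\Lambda_i^A*_{\Gamma_U}\Lambda_j^B$. Its vertices determine hyperplanes of $\bH_{V_{ij}}$, and its edges determine translates of $\bH_U$. Take a path without backtracking, with hyperplanes $W_0,\dots,W_k$, $k\ge2$, and edges $S_1,\dots,S_k$, and let $x\in W_0$, $x'\in W_k$. For $\nu<k$ let $x_\nu\in S_\nu$ be the point nearest to $S_{\nu+1}$, and let $x_k\in S_k$ be the point nearest to $x'$.

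The broken geodesic $x,x_1,\dots,x_k,x'$ has interior segments longer than $\rho$. It arrives at $x_\nu$ tangentially to $W_{\nu-1}$. It leaves $x_\nu$ inside $W_\nu$, in a direction within $O(e^{-\rho})$ of the normal to $S_\nu$, because $S_{\nu+1}$ has visual diameter $O(e^{-\rho})$. So for large $\rho$ all its angles are at least $\theta_0/2$. Such a broken geodesic is a uniform quasi-geodesic, and
\[
d(x,x')\ge(k-1)\rho-k\,c(\theta_0)\ge(k-1)\rho/2 .
\]
Hence the amalgam injects into $\Gamma_{V_{ij}}$, distinct vertices give distinct hyperplanes, and the union $Y$ of these hyperplanes is closed and quasiconvex. The amalgam acts cocompactly on $Y$, so it is convex cocompact. Applying \eqref{eq:sep} to it and intersecting with $\Gamma_{V_{ij}}$ gives $\Lambda_{ij}$ satisfying (b).
\end{proof}

\begin{Prop}\label{Sigma}
There are constants $c_k$ with the following property. For every sufficiently small $\eps=1/l$ there is a closed connected oriented $(n-2)$-manifold $\Sigma$, immersed in $M_0$, whose second fundamental form satisfies $|\nabla^k\II|\le c_k\eps$ for all $k\ge0$. It contains a copy of $Z$, mapped to $M_0$ by the natural immersion, and the Euler class of its normal bundle is
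\[
e(N\Sigma)=\pm2\,\PD[Z]\in H^2(\Sigma;\bZ).
\]
\end{Prop}
\begin{proof}
We cut each $F_{ij}$ open along $A_i\cup B_j$, assemble the results like the squares of an $l\times l$ grid on a torus, and round off the creases. The details are as follows.

Write the points of $V_{ij}$ as $\zeta+sa_i+tb_j$ with $\zeta\in U$. The function $t$ is invariant under $\Lambda^A_i$, and $s$ is invariant under $\Lambda_j^B$. We take $\rho$ so large that the collars $\{|t|<1\}$ of $A_i$ and $\{|s|<1\}$ of $B_j$ embed in $F_{ij}$ and overlap only in the neighbourhood $\{|s|,|t|<1\}$ of $Z$. Fix a smooth function $\chi$ with $\chi=0$ on $(-\infty,-\frac12]$, $\chi=1$ on $[\frac12,\infty)$, $\chi'>0$ in between and $\chi(0)=\frac12$. Put
\[
\bar a_i(s):=s\big(a_i+\chi(s)(a_{i+1}-a_i)\big),\qquad \bar b_j(t):=t\big(b_j+\chi(t)(b_{j+1}-b_j)\big).
\]
For each $(i,j)$ we use the following open pieces, all immersed in $M_0$.
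\begin{itemize}
\item The \emph{face} is $F_{ij}$ with the collars $\{|t|\le\frac12\}$ and $\{|s|\le\frac12\}$ removed.
\item The first \emph{wall} is the quotient of $\bH\cap\{\zeta+sa_i+\bar b_j(t):|t|<1\}$ by $\Lambda_i^A$, with the image of $\{|s|\le\frac12\}$ removed. The second wall is defined in the same way from $\zeta+\bar a_i(s)+tb_j$ and $\Lambda^B_j$.
\item The \emph{corner} is the quotient of $\bH\cap\{\zeta+\bar a_i(s)+\bar b_j(t):|s|,|t|<1\}$ by $\Gamma_U$.
\end{itemize}
The set defining the first wall is invariant because $\Lambda_i^A$ acts trivially on $\bR^{n,1}/(U+\bR a_i)$. Its subset $\{|s|<1\}$ lies at bounded distance from $\bH_U$, so for large $\rho$ the quotient of this subset by $\Gamma_U$ embeds, by Lemma \ref{pieces}(a). For $t<-\frac12$ the first wall coincides with one side of the collar of $A_i$ in the face $(i,j)$. For $t>\frac12$ it coincides with the opposite side of the collar of $A_i$ in the face $(i,j+1)$. For $-1<s<-\frac12$ it coincides with part of the corner $(i,j)$, and for $\frac12<s<1$ with part of the corner $(i-1,j)$. The second wall behaves symmetrically.

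Gluing along these overlaps gives a closed immersed manifold $\Sigma$, oriented by the order $(U,a,b)$. By \eqref{eq:Z}, $Z$ separates neither $A_i$ nor $B_j$. So the cut-open $F_{ij}$ has connected boundary, hence is connected, and $\Sigma$ is connected. Each corner contains the copy $\{s=t=0\}$ of $Z$.

The faces are totally geodesic. The set defining the first wall is invariant under all of $\mathrm{SO}_0(U+\bR a_i)$, and the set defining a corner is invariant under $\mathrm{SO}_0(U)$. Using these groups, any point of a wall or corner can be moved into a fixed compact subset of $\bH$. There the set in question is the intersection of $\bH$ with a submanifold of $\bR^{n,1}$ which is $O(\eps)$-close, in every $C^k$ norm, to the linear space $V_{ij}$. This proves the bounds on $\II$.

On a corner the normal space of $\Sigma$ is naturally isomorphic to
\[
\bR^{n,1}/(U+\bR\bar a_i'(s)+\bR\bar b_j'(t))=\bR^4/(\bR\bar a'_i(s)+\bR\bar b'_j(t)).
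\]
The same holds on walls and faces, with $\bar a_i'$ or $\bar b_j'$ replaced by $a_i$ or $b_j$ as appropriate, and in each case the group by which we divide acts trivially on this quotient. The two vectors thus fit together to give maps $(1,\tilde\alpha),(1,\tilde\beta):\Sigma\to\bR^4$. The map $(x_0,x)\mapsto x-x_0\tilde\alpha$ identifies the normal space with $\bR^3/\bR(\tilde\alpha-\tilde\beta)$. Hence $N\Sigma$ is the pull-back of $TS^2$ under $(\tilde\alpha-\tilde\beta)/|\tilde\alpha-\tilde\beta|$.

Define $\psi=(\psi_1,\psi_2):\Sigma\to(\bR/\bZ)^2$ by $\eps(i+\chi(s),j+\chi(t))$ on the corner $(i,j)$, by $\eps(i,j+\chi(t))$ and $\eps(i+\chi(s),j)$ on the walls, and by $\eps(i,j)$ on the face. Then $\tilde\alpha=\alpha\circ\psi_1+O(\eps)$ and $\tilde\beta=\beta\circ\psi_2+O(\eps)$. So our map to $S^2$ is homotopic to $\psi$ followed by the Gauss map of the link $(\alpha,\beta)$, which has degree $\pm1$. The point $\eps(\frac12,\frac12)$ is a regular value of $\psi$ whose preimage is one copy of $Z$. Since $TS^2$ has Euler number $2$, the formula for $e(N\Sigma)$ follows.
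\end{proof}

Let $\pi$ be the projection to $\Sigma$ of the unit normal bundle, $\vartheta$ its connection form, and $\mathcal A_\xi$ the shape operator of a unit normal $\xi$. Under the normal exponential map, the hyperbolic metric pulls back to
\begin{equation}\label{eq:Fermi}
g_N=\dif r^2+\sinh^2\!r\;\vartheta^2+\big|(\cosh r-\sinh r\,\mathcal A_\xi)\,\dif\pi\big|^2
\end{equation}
on $N\Sigma$. For small $\eps$ this is a complete metric, and the tube $\{r\le1\}$ is convex. So $N\Sigma\to M_0$ is a covering, and $\pi_1\Sigma$ is a convex cocompact subgroup of $\Gamma$. By \eqref{eq:sep}, for each $R$ the tube $\{r\le R\}$ embeds isometrically in some finite cover $M_R$ of $M_0$.

\section{Computation of the curvature operator}\label{secCurv}
We can now state the main theorem; it is restated and proved as Theorem \ref{mainrep}. Put
\begin{equation}\label{eq:deltan}
\delta_n:=\frac1{3-n+\sqrt{4n^2-16n+13}}>\frac1{n-1}.
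\end{equation}

\begin{Th}\label{main}
For every $n\ge4$ and $0<\delta<\delta_n$ there is a closed oriented Einstein $n$-manifold $X$ with holonomy $\mathrm{SO}(n)$ and $p_1(X)\neq0$ in $H^4(X;\bQ)$, whose sectional curvatures lie in $[-\kappa,-\delta\kappa]$ for some $\kappa>0$.
\end{Th}

We begin with the untwisted case of \eqref{eq:ansatz}. Let
\[
u_0:=\frac{1+\sqrt{4m^2-8m+1}}{2m}\in\Big(\frac34,\,1-\frac1{2m}\Big)
\]
be the positive root of $mu^2-u-(m-2)$. For $u\ge u_0$ we put
\begin{equation}\label{eq:zyf}
z:=\frac{u_0}u,\qquad y:=y_0z^m,\qquad f(u):=u^2\Big(1+\frac y{m-2}\Big)-1 ,
\end{equation}
where
\begin{equation}\label{eq:y0}
y_0:=(m-2)(u_0^{-2}-1)=2-\frac1{u_0}<\frac{2m-2}{2m-1}.
\end{equation}
Then
\begin{equation}\label{eq:fprime}
f'=u(2-y)>0,\qquad f''=2+(m-1)y,\qquad f(u_0)=0,\qquad f'(u_0)=1 .
\end{equation}
The \emph{model metric} is
\begin{equation}\label{eq:model}
g_0:=\frac{\dif u^2}{f}+f\,\dif\theta^2+u^2g_{\mathrm{hyp}},
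\end{equation}
where $g_{\mathrm{hyp}}$ is the metric of hyperbolic $(n-2)$-space. If $\theta$ has period $4\pi$, then $g_0$ is a smooth complete metric on $\bR^n$ with bounded geometry. If $\theta$ has period $2\pi$, it is an orbifold metric with isotropy $\bZ/2$ along $u=u_0$.

Choose an orthonormal coframe with $\theta^1=\dif u/\sqrt f$ and $\theta^2=\sqrt f\,\dif\theta$, and let the indices $I,J$ run from $3$ to $n$. We normalise the curvature operator $\mathscr R$ so that it equals $-\mathrm{id}$ on hyperbolic space.

\begin{Prop}\label{spectrum}
The forms $\theta^1\wedge\theta^2$, $\theta^1\wedge\theta^I$, $\theta^2\wedge\theta^I$ and $\theta^I\wedge\theta^J$ $(I<J)$ are an eigenbasis of the curvature operator of $g_0$. The eigenvalues are
\[
K_{12}=-1-\frac{m-1}2\,y,\qquad K_{1I}=K_{2I}=-1+\frac y2,\qquad K_{IJ}=-1-\frac y{m-2}.
\]
In particular $\Ric(g_0)=-mg_0$.
\end{Prop}
\begin{proof}
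The metric is a warped product over the surface with metric $\dif u^2/f+f\dif\theta^2$. This surface has Gauss curvature $-f''/2$. On it $|\dif u|^2=f$, and the Hessian of $u$ is $f'/2$ times the metric. The warped product formulas show that $\mathscr R$ is diagonal, with eigenvalues $-f''/2$, $-f'/2u$ and $-(1+f)/u^2$. Now use \eqref{eq:zyf} and \eqref{eq:fprime}. Finally, $K_{12}+(m-1)K_{1I}=2K_{1I}+(m-2)K_{IJ}=-m$.
\end{proof}

\section{Pinching and a barrier function}\label{secPinch}
Let $\Rc$ denote the usual action of the curvature tensor on symmetric $2$-tensors, normalised by $\Rc g=\Ric$.

\begin{Cor}\label{pinch}
The sectional curvatures of $g_0$ lie in the interval
\[
\mathcal I:=\Big[-1-\frac{m-1}2\,y_0,\ -1+\frac{y_0}2\Big],
\]
whose endpoints are negative and have ratio $\delta_n$. The largest eigenvalue of $\Rc$ is
\[
\mu:=1+\frac{m-1}2\,y<\frac{m+1}2 .
\]
\end{Cor}
\begin{proof}
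Sectional curvatures are convex combinations of eigenvalues of $\mathscr R$, and $0<y\le y_0<1$. The ratio of the endpoints is $(2-y_0)/(2+(m-1)y_0)=1/(2mu_0-m+1)=\delta_n$.

Since $\mathscr R$ is diagonal, $(\Rc h)_{pq}=-K_{pq}h_{pq}$ for $p\ne q$, and $(\Rc h)_{pp}=\sum_{q\ne p}K_{pq}h_{qq}$. On diagonal tensors the eigenvalues are therefore $-K_{12}$, $-K_{IJ}$, $-m$ and $K_{12}-2K_{1I}$. Among all these numbers the largest is $-K_{12}$.
\end{proof}

The next lemma provides a positive supersolution for the scalar operator $-\Delta-2\mu$, where $\Delta=\operatorname{tr}\nabla^2$. It matters that the supersolution is constant in the $n-2$ hyperbolic directions and is square integrable in the other two.

\begin{Lem}\label{barrier}
There are $\lambda,c>0$ and a non-empty open interval of exponents $\nu\in(m/2,m)$ for which the function $w_\nu:=u^{-\nu}\exp(\lambda z^2/2)$ satisfies
\[
-\Delta_{g_0}w_\nu\ge(2\mu+c)\,w_\nu .
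\]
\end{Lem}
\begin{proof}
On functions of $u$ we have $\Delta w=u^{1-m}(u^{m-1}fw')'$. Put $D:=-uw_\nu'/w_\nu=\nu+\lambda z^2$ and
\[
v:=\frac f{u^2}=1-z^2-\frac{y_0}{m-2}(z^2-z^m),\qquad 0\le v\le1-z^2 .
\]
Then $-\Delta w_\nu/w_\nu-2\mu$ equals
\[
G_\nu(z):=D(2-y)+v\big((m-2)D-2\lambda z^2-D^2\big)-2-(m-1)y .
\]
This is a polynomial in $z$ and $\nu$. It suffices to find one $\nu\in(m/2,m)$ with $G_\nu>0$ on $[0,1]$.

For $m\ge4$ take $\lambda=1$ and $\nu=m-1$. Then
\[
G_\nu=2D-2-(D+m-1)y-v\big(D(1+z^2)+2z^2\big),
\]
and $G_\nu(0)=m-3>0$. For $0<z\le1$, \eqref{eq:y0} gives $(D+m-1)y<(2m-2)z^4$. Hence
\[
G_\nu>(1-z^2)\big((m-1)(1+z^2)-2-3z^2-z^4\big)\ge(1-z^2)(1-z^4)\ge0 .
\]

For $m=3$ take $\lambda=2/3$. Here $y_0=(5-\sqrt{13})/2<7/10$. For $\nu=2$ and $0<z\le1$, expanding gives
\begin{align*}
\frac{G_2}{z^2}&=2y_0-6y_0z+\Big(\frac{26}9+\frac{10}3y_0\Big)z^2-4y_0z^3+\frac49z^4(1+y_0-y_0z)\\
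&\ge2y_0(1-z)^3+z^2\Big(\frac{26}9-\frac83y_0-2y_0z+\frac49z^2\Big)\\
&>\frac{z^2}{45}\,(46-63z+20z^2)>0 .
\end{align*}
At $z=0$ we have $G_\nu(0)=\nu(3-\nu)-2$. So $G_2(0)=0$, and $\partial G_\nu/\partial\nu<0$ near $(z,\nu)=(0,2)$. It follows that $G_\nu>0$ on $[0,1]$ for $\nu$ slightly smaller than $2$.
\end{proof}

\section{Einstein metrics on the normal bundle}\label{secOpen}
We use the Bianchi gauge, as in \cite[Chapter I]{Bi}. For a reference metric $g$ put
\[
E_g:=\Ric(g)+mg,\qquad L_g:=\nabla^*\nabla-2\Rc,\qquad \mathcal B_gh:=\delta_gh+\tfrac12\,\dif\operatorname{tr}_gh ,
\]
where $\delta_g$ is minus the divergence, with adjoint $\delta_g^*$. The gauged Einstein equation $E_{g+h}+\delta^*_{g+h}\mathcal B_gh=0$ has the form
\begin{equation}\label{eq:gauged}
L_gh=-2E_g-E_g\circ h-h\circ E_g+Q_g(h).
\end{equation}
Here $Q_g(h)$ is a smooth function of $(h,\nabla h,\nabla^2h)$, affine in $\nabla^2h$ and vanishing to second order at $0$, with coefficients controlled by the curvature of $g$.

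Suppose that $h$ solves \eqref{eq:gauged} and that $\Ric(g+h)<0$. Applying $\mathcal B_{g+h}$ to the equation shows that $\omega:=\mathcal B_gh$ satisfies $\nabla^*\nabla\omega=\Ric(\omega)$ with respect to $g+h$. If the space is compact, or if $\omega$ tends to zero at infinity, the maximum principle gives $\omega=0$. Then $g+h$ is Einstein.

Let $\Sigma$ be as in Proposition \ref{Sigma}. Let $\mathcal N$ be the orbifold with underlying space $N\Sigma$ and isotropy $\bZ/2$ along the zero section. We parametrise its radial direction by $u\ge u_0$, with $u=\cosh r$ for $u\ge3$. Fix a smooth function $\eta(u)$ which vanishes for $u\le2$ and equals $\tanh r=\sqrt{1-u^{-2}}$ for $u\ge3$. The twisted version of \eqref{eq:model} is
\begin{equation}\label{eq:twisted}
g_1:=\frac{\dif u^2}f+f\,\vartheta^2+u^2\big|(1-\eta(u)\mathcal A_\xi)\,\dif\pi\big|^2 .
\end{equation}
By \eqref{eq:fprime} this is a smooth complete orbifold metric on $\mathcal N$. All local norms are computed on the universal orbifold cover. In this section the constants do not depend on $\eps$ or $\Sigma$.

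\begin{Lem}\label{approx}
Every unit ball in the universal cover of $(\mathcal N,g_1)$ can be identified with a domain in the model, preserving $u$, so that $g_1-g_0=O(\eps)$ in every $C^k$ norm. For $u\ge3$ we have $g_1-g_N=O(u^{-m})$ in every $C^k$ norm. Consequently
\[
|\nabla^kE_{g_1}|\le C_k\min(\eps,u^{-m})\le C_k\,\eps^{1-\nu/m}u^{-\nu}\qquad(0<\nu<m).
\]
\end{Lem}
\begin{proof}
Since $u>3/4$, a unit ball projects into a ball of radius $2$ in the universal cover of $\Sigma$. On the latter we use normal coordinates and a radially parallel normal frame. By Proposition \ref{Sigma} and the equations of Gauss and Ricci, the tensors $g_\Sigma-g_{\mathrm{hyp}}$ and $\vartheta-\dif\theta$, and the shape operators of the frame, are $O(\eps)$ in every $C^k$ norm on this ball.

In \eqref{eq:twisted} these quantities are multiplied by $u^2$, $f$, $f\,\dif\theta$ or $u^2\eta$, and the shape operators also by functions of $\theta$ where $u\ge2$. Now $f$ and $f\,\dif\theta$ are smooth along the axis, $f\le u^2$, and a horizontal unit covector of $g_{\mathrm{hyp}}$ has $g_0$-length $1/u$. So all the resulting terms are $O(\eps)$ with respect to $g_0$, together with their covariant derivatives. This is the first claim.

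For $u\ge3$, the metric \eqref{eq:Fermi} is obtained from \eqref{eq:twisted} by replacing $f$ with $u^2-1$, and $f/(u^2-1)=1+O(u^{-m})$. This is the second claim. The last one follows because both $g_0$ and $g_N$ are Einstein with constant $-m$.
\end{proof}

From now on we fix an exponent $\nu$ as in Lemma \ref{barrier} and write $w:=w_\nu$.

\begin{Prop}\label{open}
For all sufficiently small $\eps$ there is a smooth Einstein metric $g_2=g_1+h$ on $\mathcal N$, with $\Ric(g_2)=-mg_2$, such that $|\nabla^kh|\le C_k\,\eps^{1-\nu/m}u^{-\nu}$ for all $k\ge0$.
\end{Prop}
\begin{proof}
Write $L=L_{g_1}$, and let $\mu_1$ be the largest eigenvalue of $\Rc$ for $g_1$. Since $|\nabla w|+|\nabla^2w|\le Cw$, Lemmas \ref{barrier} and \ref{approx} give
\[
-\Delta_{g_1}w\ge(2\mu_1+c/2)\,w
\]
for small $\eps$. By Kato's inequality, $\Delta|h|\ge-2\mu_1|h|-|Lh|$ wherever $h\ne0$. At a positive interior maximum of $|h|/w$ we also have $\Delta|h|\le(|h|/w)\,\Delta w$. So at such a point
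\begin{equation}\label{eq:max}
\frac{|h|}w\le\frac2c\,\frac{|Lh|}w .
\end{equation}

It follows that the Dirichlet problem for $L$ on each compact suborbifold $\{u\le T\}$ has trivial kernel. It has index zero, so it is solvable, and its solutions satisfy $\sup|h|/w\le\frac2c\sup|Lh|/w$. Fix $\sigma\in(0,1)$. Letting $T\to\infty$ and using interior Schauder estimates, we see that
\[
L:wC^{2,\sigma}\longrightarrow wC^{0,\sigma}
\]
is onto, with a bound on the solution that is independent of $\eps$ and $\Sigma$. It is also injective. Indeed, if $Lh=0$ and $|h|\le Cw$, then $|h|/w_{\nu'}$ tends to zero at infinity for a slightly smaller exponent $\nu'$, and \eqref{eq:max} for $w_{\nu'}$ gives $h=0$.

By Lemma \ref{approx}, $E_{g_1}$ has norm $O(\eps^{1-\nu/m})$ in $wC^{0,\sigma}$. Since $w$ is bounded,
\begin{equation}\label{eq:quad}
\|Q(h)-Q(h')\|\le C\big(\|h\|+\|h'\|\big)\,\|h-h'\|
\end{equation}
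for small $h,h'\in wC^{2,\sigma}$, where the norm on the left is that of $wC^{0,\sigma}$. The contraction principle therefore gives a solution of \eqref{eq:gauged} with $\|h\|=O(\eps^{1-\nu/m})$. Schauder estimates for this quasilinear elliptic equation give the bounds on higher derivatives. Finally, $\Ric(g_1+h)<0$ and $\mathcal B_{g_1}h$ tends to zero at infinity, so $g_1+h$ is Einstein.
\end{proof}

\section{Closed manifolds and their Pontryagin class}\label{secClosed}
We now fix a small $\eps$, and with it $\Sigma$ and $g_2$. The constants in this section may depend on these data, but not on the large parameter $R$.

Recall that the tube $\{r\le R\}$ of $N\Sigma$ embeds in a finite cover $M_R$ of $M_0$. Replacing this tube by $\{u\le\cosh R\}\subset\mathcal N$ gives a closed orbifold $\mathcal O_R$, with underlying space $M_R$ and isotropy $\bZ/2$ along $\Sigma$. Let $g_R$ be the metric on $\mathcal O_R$ which equals $g_2$ for $u\le\cosh(R-1)$, is the hyperbolic metric outside the tube, and equals $g_N+\phi(r-R)(g_2-g_N)$ in between. Here $\phi$ is a fixed cut-off function, equal to $1$ near $-1$ and to $0$ near $0$.

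\begin{Prop}\label{closed}
If $\eps$ is small enough, then for all large $R$ there is an Einstein metric $g_R+h_R$ on $\mathcal O_R$, and $\|h_R\|_{C^2}\to0$ as $R\to\infty$.
\end{Prop}
\begin{proof}
The orbifolds $(\mathcal O_R,g_R)$ have uniformly bounded geometry, because outside a fixed neighbourhood of $\Sigma$ they are uniformly close to subsets of covers of $M_0$. So the Sobolev embeddings, multiplication estimates and elliptic estimates used below hold with uniform constants.

By Lemma \ref{approx} and Proposition \ref{open}, $g_2-g_N=O(e^{-\nu r})$ with all derivatives. Hence $E_{g_R}$ is $O(e^{-\nu R})$ with all derivatives, and it is supported in a shell of volume $O(e^{mR})$. Since $\nu>m/2$,
\[
\|E_{g_R}\|_{H^n}\le Ce^{(m/2-\nu)R}\longrightarrow0 .
\]

On any closed Riemannian orbifold, the Weitzenb\"ock formula for $h$ regarded as a $T^*$-valued one-form gives Koiso's inequality \cite{K}, \cite[Section 12.H]{Be},
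\[
\int|\nabla h|^2\ge\int\big(\langle\Rc h,h\rangle-\langle\Ric\circ h,h\rangle\big).
\]
At every point, the curvature tensor of $g_R$ is close to that of $g_0$ at some point, or to that of hyperbolic space. The error is at most $C_0\eps^{1-\nu/m}+Ce^{-\nu R}$, with $C_0$ independent of $\eps$. By Corollary \ref{pinch} we have $m-\mu>(m-1)/2\ge1$. For small $\eps$ and large $R$ this yields
\[
\int\langle L_{g_R}h,h\rangle\ge-\int\big(\langle\Ric\circ h,h\rangle+\langle\Rc h,h\rangle\big)\ge\frac12\int|h|^2 .
\]
Thus $L_{g_R}:H^{n+2}\to H^n$ is invertible with uniformly bounded inverse. The space $H^n$ is an algebra and $H^{n+2}\subset C^3$, so \eqref{eq:quad} holds in these norms. The contraction principle gives a solution $h_R$ of \eqref{eq:gauged} with $\|h_R\|_{H^{n+2}}\to0$. It is smooth by elliptic regularity. Since $\Ric(g_R+h_R)<0$, the metric $g_R+h_R$ is Einstein.
\end{proof}

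\begin{Lem}\label{cover}
The orbifold $\mathcal O_R$ is finitely covered by a closed connected oriented manifold $X$. If $\varpi:X\to M_R$ is the underlying map, then
\[
p_1(X)=\pm\tfrac32\,\varpi^*\PD[Z]\ne0\quad\text{in }H^4(X;\bQ).
\]
\end{Lem}
\begin{proof}
The manifold $M_R$ is aspherical. So by (P2) it has a finite cover $M'$ on which the mod $2$ reduction of $\PD[\Sigma]$ pulls back to zero. Let $\Sigma'\subset M'$ be the preimage of $\Sigma$. By the exact sequence of the pair $(M',M'\setminus\Sigma')$ and the Thom isomorphism, some class in $H^1(M'\setminus\Sigma';\bZ/2)$ is non-zero on every meridian of $\Sigma'$. It defines a double cover $X\to M'$ branched along $\Sigma'$, and $X\to\mathcal O_R$ is an orbifold covering.

Let $x\in H^2(X;\bQ)$ be dual to the ramification locus, so that $2x=\varpi^*\PD[\Sigma]$, and let $\mathcal L$ be the complex line bundle dual to this locus. The map $\varpi$ is a local diffeomorphism away from the locus and is the squaring map on its normal discs. Hence $TX\oplus\mathcal L^2$ and $\varpi^*TM_R\oplus\mathcal L$ are stably isomorphic, which gives the usual formula for ramified coverings \cite{Hi},
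\[
p_1(X)=\varpi^*p_1(M_R)+x^2-(2x)^2 .
\]
A hyperbolic manifold has vanishing rational Pontryagin classes. So $p_1(X)=-\frac34\varpi^*(\PD[\Sigma]^2)$.

The class $\PD[\Sigma]^2$ is Poincar\'e dual to the image of $e(N\Sigma)\cap[\Sigma]$ in $M_R$. By Proposition \ref{Sigma} it equals $\pm2\,\PD[Z]$, and this is non-zero by \eqref{eq:Z}. Finally, $\varpi$ has non-zero degree, so $\varpi^*$ is injective on rational cohomology.
\end{proof}

\begin{Th}\label{mainrep}
For every $n\ge4$ and $0<\delta<\delta_n$ there is a closed oriented Einstein $n$-manifold $X$ with holonomy $\mathrm{SO}(n)$ and $p_1(X)\neq0$ in $H^4(X;\bQ)$, whose sectional curvatures lie in $[-\kappa,-\delta\kappa]$ for some $\kappa>0$.
\end{Th}
\begin{proof}
Lift the metric of Proposition \ref{closed} to the manifold $X$ of Lemma \ref{cover}. It is a smooth Einstein metric. The interval $\mathcal I$ of Corollary \ref{pinch} contains $-1$. So by Lemma \ref{approx} and Propositions \ref{open} and \ref{closed}, choosing first $\eps$ small and then $R$ large puts all sectional curvatures in any prescribed neighbourhood of $\mathcal I$. This gives the pinching. At points outside the tube the curvature operator is close to $-\mathrm{id}$, hence invertible. The holonomy algebra contains its image, and is therefore $\mathfrak{so}(n)$.
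\end{proof}

These metrics are not locally symmetric, since a locally symmetric space with holonomy $\mathrm{SO}(n)$ has constant curvature and hence $p_1=0$. Rational Pontryagin classes are topological invariants and survive in finite covers. So no finite cover of $X$ is homeomorphic to a hyperbolic manifold or to a Gromov--Thurston manifold. Finally, $\delta_4=1/(\sqrt{13}-1)>0.38$ and $\delta_5=1/(\sqrt{33}-2)>\frac14$, and the signature theorem gives the first assertion below.

\begin{Cor}\label{four}
There are closed oriented Einstein four-manifolds of non-zero signature whose sectional curvatures lie in $[-1,-0.38]$. There are closed, strictly $\frac14$-pinched, negatively curved Einstein five-manifolds with non-zero rational first Pontryagin class.
\end{Cor}

\end{document}
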